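# Particles in the two-dimensional Ising field theory with a magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the scaling limit of the planar Ising model in a magnetic field, at or below the critical temperature. We prove that its mass spectrum below twice the mass gap is discrete. In particular, the lowest mass is an isolated particle created by the spin field. At the critical temperature this proves the upper gap conjectured by Camia, Jiang and Newman. Below the critical temperature we prove the confinement predicted by McCoy and Wu: a weak field breaks the two-kink continuum into poles, and there are particles whose masses are given asymptotically by the zeros of the Airy function.

## 1. Introduction

Consider the Ising model on $a\mathbb Z^2$ with weight $\exp(\beta\sum\sigma_x\sigma_{x'}+H\sum\sigma_x)$, where
$$\beta=\beta_c+\tau a,\qquad H=ha^{15/8},\qquad \tau\ge0,\quad h>0 .$$
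As $a\to0$, the field $\Phi^a(f)=a^{15/8}\sum_x f(x)\sigma_x$ converges to a Euclidean field $\Phi$. For $\tau=0$ this is due to Camia, Garban and Newman [CGN]. Section 2.3 covers all $\tau\ge 0$.

The associated quantum field theory has Hilbert space, momentum and energy
$$\mathcal H=\mathbb C\Omega\oplus L^2(\mathbb R,dp;\mathcal K),\qquad \mathsf P=p,\qquad \mathsf H=\sqrt{p^2+\mathsf M^2}.$$
The *mass operator* $\mathsf M$ acts on $\mathcal K$. Its eigenvalues are the masses of the stable particles. The covariance of $\Phi$ has the Källén–Lehmann form
$$G(x)=\int K_0(s|x|)\,\rho(ds),\qquad \operatorname{supp}\rho\subset\operatorname{spec}\mathsf M .$$
Put $m=m(\tau,h)=\inf\operatorname{supp}\rho$.

### Previous work

Zamolodchikov [Z] predicted that for $\tau=0$ there are eight particles, with masses governed by $E_8$. McCoy and Wu [MW] predicted that for $\tau>0$ a weak field confines kinks into a tower of bound states.

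Camia [C] outlined a programme to construct the field at $\tau=0$ and to show that it is massive. Camia, Jiang and Newman [CJN1] completed it by proving $0<m(0,h)<\infty$. They also showed that the lattice mass is of order $H^{8/15}$; see [KR] for another proof.

A mass gap does not imply that particles exist. For $\tau>0$ and $h=0$, for example, $\rho$ has a gap but no atoms. In [CJN2, Appendix B] it is conjectured that, for $\tau=0$, the measure $\rho$ also has a gap above $m$.

Ornstein–Zernike asymptotics are known on the lattice at fixed $H>0$ [Ott], and near criticality in zero field [DAM]. Neither result covers the magnetic scaling limit. An isolated lowest mass was recently obtained for a different theory, the $O(3)$ model [OAI].

### Results

**Theorem 1.** *Let $\tau\ge0$ and $h>0$.*

*(a) We have $\min\operatorname{spec}\mathsf M=m$, and $\mathbf 1_{[0,E]}(\mathsf M)$ has finite rank for every $E<2m$.*

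*(b) The point $m$ is an isolated atom of $\rho$. For every $E\in(m,2m)$ there are finitely many masses $m=m_1<\dots<m_k\le E$ and weights $Z_j>0$ such that*
$$G(x)=\sum_{j=1}^k Z_jK_0(m_j|x|)+O(e^{-E|x|})\qquad(|x|\to\infty).$$

*(c) Let $\mathfrak m(H)$ be the inverse correlation length along an axis of $\mathbb Z^2$ at $\beta_c$. Then $\mathfrak m(H)/H^{8/15}\to m(0,1)$ as $H\downarrow0$.*

By (a), Haag–Ruelle scattering theory [GJ, Ch. 13] applies to the magnetic Ising field. Its two-particle states fill $[2m,\infty)$, so the threshold $2m$ is optimal.

For $\tau>0$, let $m_0=4\tau$ be the kink mass. Let $\bar\sigma=\lim a^{-1/8}\langle\sigma_0\rangle^+_{H=0}$ be the spontaneous magnetization. Write $-z_1>-z_2>\cdots$ for the zeros of the Airy function.

**Theorem 2.** *Fix $\tau>0$ and let $h\downarrow0$.*

*(a) We have $m\ge 2m_0$ and $m\to2m_0$. On $[2m_0,4m_0)$ the measure $\rho$ is purely atomic. Every open subinterval contains an atom once $h$ is small enough.*

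*(b) For every $n\ge1$, the measure $\rho$ has an atom at a mass*
$$M_n(h)=2m_0+z_n\,\frac{(2\bar\sigma h)^{2/3}}{m_0^{1/3}}+o(h^{2/3}).$$

Part (b) is the McCoy–Wu mass formula. We do not prove that these are the only masses near $2m_0$. We also do not obtain the $E_8$ mass ratios, and we do not treat $\tau<0$.

### Method

The proof of Theorem 1 compares the gap on a circle of length $L$ with $m$, shows that only $O(L)$ states have low energy, and then resolves these states by momentum. This scheme appears in [OAI], including the use of torus symmetry and a polynomial cutoff. There it is applied to the two-point function, with states counted up to energy $3m/2$. Sections 5 and 6 carry it out on the whole Hilbert space and up to $2m$.

The inputs of [OAI] come from a renormalization construction and from internal symmetry, and neither is available here. We replace them by two new estimates. Section 3 shows that minus boundary conditions are screened, uniformly in $a$. Section 4 uses a strong auxiliary field and the GHS inequality to show that no state lighter than $m$ can hide from the spin field.

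Theorem 2(b) needs a separate argument, given in Section 7. It turns the two-kink picture of [MW, FZ] into approximate eigenvectors of the interacting transfer matrix.

## 2. Preliminaries

Points are written $x=(t,y)$, and a *row* is a line of constant $t$. Lattice distances are taken in the sup norm, and $\Lambda_r=[-r,r]^2$. A *block* is a unit square centred at an integer point. A *minus path* is a nearest-neighbour path of minus spins. A *ferromagnet* is an Ising measure on a finite graph with nonnegative couplings and fields, or a weak limit of such measures.

The mesh $a$ is always small, and constants $c,C$ never depend on it. We use the FKG and Griffiths inequalities and the FK representation with a ghost vertex. We also use GHS: in a ferromagnet, $\langle\sigma_x;\sigma_{x'}\rangle$ decreases when the fields increase.

### 2.1 Known results at zero field

**(I1)** For $a\le r\le1$ we have $\langle\sigma_0\rangle^+_{\Lambda_r}\le C(a/r)^{1/8}$. Under the wired FK measure on $\Lambda_3$, with probability at least $c$ no open path joins $\Lambda_1$ to $\partial\Lambda_2$. If $\tau>0$, then in infinite volume a dual-open path joins a given block to distance $r$ with probability at most $Ce^{-cr}$.

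See [DHN] for $\tau=0$. For $\tau>0$ see [DM, Theorems 1.3, 1.4 and §2], together with the exact correlation length.

**(I2)** For every $\varepsilon>0$ there is $K$ such that the following holds for all large $n$. Consider the critical free FK measure on $[0,3n]\times[0,n]\cap\mathbb Z^2$. With probability at least $1-\varepsilon$, some lattice path crosses the rectangle lengthwise, up to one step at each end, and is covered by at most $K$ clusters, each with at least $n^{15/8}/K$ vertices.

This is the chain lemma of [CJN1, §3; Lemma 6 in the arXiv version].

**(I3)** At distinct points, $a^{-n/8}\langle\sigma_{x_1}\cdots\sigma_{x_n}\rangle^+$ converges to a Euclidean invariant limit.

See [CHI] for $\tau=0$, and [PT, Pal, Park] for $\tau>0$.

We record two consequences of (I1). Suppose that the box $x+\Lambda_r$, with $a\le r\le1$, carries fields in $[0,H]$. Some of its edges may be deleted. Then, for any boundary spins,
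$$|\langle\sigma_x\rangle|\le C(a/r)^{1/8}.\tag{1}$$
Indeed, by FKG and Griffiths it suffices to treat the full box with plus boundary and field $H$. By GHS, the field adds at most
$$H\sum_{x'}\langle\sigma_0\sigma_{x'}\rangle^+_{\Lambda_r,0}\le CH(r/a)^{7/4}\le C(a/r)^{1/8}.$$
Conditioning outside disjoint boxes then gives
$$|\langle\sigma_{x_1}\cdots\sigma_{x_n}\rangle|\le\prod_iC(a/d_i)^{1/8},\qquad d_i=a\vee\Big(1\wedge\min_{j\ne i}|x_i-x_j|\Big).\tag{2}$$

### 2.2 Mixing

We use the monotone form of disagreement percolation [BM]. For boundary conditions $\xi\le\xi'$ and a set $B$,
$$\|\nu^\xi-\nu^{\xi'}\|_{\mathrm{TV}(B)}\le\nu^\xi(\text{a minus path joins }B\text{ to the boundary}).\tag{3}$$
To see this, reveal the minus cluster of the boundary in the lower configuration, one site at a time, in a monotone coupling. The unrevealed region then has plus boundary spins in both configurations, so the two can be completed identically.

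Given a scale $b$, call $z\in b\mathbb Z^2$ *good* if the annulus $\{b<|x-z|<2b\}$ contains a lattice circuit around $z$ whose vertices are all joined to the ghost within the annulus. Otherwise call $z$ *bad*. No minus path crosses the annulus of a good point.

**Lemma 3.** *There is an absolute constant $\kappa$ with the following property. Let $b\ge\kappa a$. Suppose that, in a region $R$, a ferromagnet is the square-lattice model with coupling $\beta\ge\beta_c$ and fields at least $\kappa(a/b)^{15/8}$.*

*Then any $n$ given points whose annuli lie in $R$ are all bad with probability at most $e^{-10n}$. The probability that a minus path starts in a given $b\times b$ square and reaches distance $r$, staying $3b$ away from $R^c$, is at most $Ce^{-r/b}$.*

*Proof.* Place a bounded number of $3k\times k$ lattice rectangles in the annulus, with $k=\lfloor b/10a\rfloor$, so that their lengthwise crossings contain a circuit. Given all other edges, the FK measure in one rectangle dominates the free measure at $\beta_c$ with field $H'=\kappa(a/b)^{15/8}$.

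Under that measure the lattice edges dominate the zero-field measure, and the event in (I2) is increasing. Given the lattice edges, a cluster $\mathcal C$ is joined to the ghost with probability $\tanh(H'|\mathcal C|)$. So, given all edges outside its annulus, $z$ is bad with probability at most $C(\varepsilon+Ke^{-c\kappa/K})$. This can be made arbitrarily small.

Among any $n$ points, at least $n/49$ have disjoint annuli. This proves the first claim.

A minus path of diameter $r\ge10b$ meets the squares centred at a $*$-connected set of at least $r/b$ bad points. At most $e^{4n}$ $*$-connected sets of size $n$ contain a given point. This proves the second claim. ∎

Changing the unit of length by a factor $b$ replaces $(\tau,h)$ by $(\tau b,hb^{15/8})$. **Until Section 7 we therefore assume $h\ge\kappa$**, so that Lemma 3 applies with $b=1$.

**Lemma 4.** *Let $B$ be a union of $N$ blocks. Two ferromagnets that coincide with our model in the $r$-neighbourhood of $B$ differ on $B$ by at most $CNe^{-cr}$ in total variation.*

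*In the plane, and on cylinders of large integer circumference $L$, bounded local observables at distance $r$ have covariance $O(e^{-cr})$, and*
$$0\le\langle\sigma_x;\sigma_{x'}\rangle\le Ca^{1/4}(|x-x'|\vee a)^{-1/4}e^{-c|x-x'|}.\tag{4}$$
*If $3\le|x-x'|\le L/2$, the cylinder and plane values of $\langle\sigma_x;\sigma_{x'}\rangle$ differ by at most $Ca^{1/4}e^{-cL}$.*

*Proof.* By (3) and Lemma 3, each measure is close on $B$ to the plus measure of the neighbourhood. If $B$ consists of two distant parts, that plus measure is a product. This gives the covariance bound for bounded observables.

For distant spins, replace $\sigma_x$ by its conditional expectation given the outside of $x+\Lambda_1$, which is $O(a^{1/8})$ by (1). For nearby spins use (2). For the last claim take $r=L/8$. ∎

### 2.3 The continuum theory

At zero field, the moments of $\Phi^a$ converge by (I3) and (2), since $\prod_i d_i^{-1/8}$ is locally bounded in $L^2$. The Griffiths and GHS inequalities give
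$$\langle e^{\Phi^a(f)}\rangle\le\exp\big(\langle\Phi^a(|f|)\rangle+\tfrac12\operatorname{Var}\Phi^a(|f|)\big).$$
So the zero-field plus state converges. It still converges after tilting by $e^{h\Phi^a(\mathbf 1_D)}$ for a disc $D$, and this limit is invariant under the symmetries of $D$.

By Lemma 4, as $D\uparrow\mathbb R^2$ the tilted measures approximate our model locally, uniformly in $a$. Hence $\Phi^a$ converges, with all moments, to a Euclidean invariant field. Reflection positivity passes to the limit. The last display and (4) give the regularity required for Osterwalder–Schrader reconstruction [GJ, Ch. 6 and 19].

Lemma 4 gives $\mathsf H\ge c$ on $\Omega^\perp$. The decomposition of $\mathcal H$ in Section 1 is then the standard one for a massive representation of the Poincaré group. Finally, Griffiths' inequality and (1) give $G(x)\ge c|x|^{-1/4}-C$. So $\rho\neq0$ and $0<m<\infty$.

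## 3. Screening of minus boundary conditions

From now on $1/a$ is an integer. On the infinite cylinder of integer circumference $L$, the rows form a reversible Markov chain. Let $\mu$ be its stationary law and $P$ its transition operator over one unit of time. The transfer matrix is positive definite, so $P$ has eigenvalues
$$1=x_0>x_1(L)\ge x_2(L)\ge\dots>0 .$$

Pinning spins to minus takes us outside the class of ferromagnets. We first bound the cost of such pinning.

**Lemma 5.** *Consider our model on any finite subgraph of the cylinder. Let $S$ be a set of vertices on rows of integer time, meeting at most $n$ blocks. Let $Z^\pm$ be the partition functions with $\sigma=\pm1$ on $S$ and no field on $S$. Then $Z^-/Z^+\ge e^{-Cn}$.*

*Proof.* Let $U$ be the union of the blocks within distance 10 of those meeting $S$. By FKG, pinning all spins outside $U$ to plus decreases the ratio.

At zero field, the new ratio is the probability that no open path joins $S$ to $U^c$, in the FK measure with $S\cup U^c$ wired. Any such path crosses the annulus around a block centre at distance exactly 5 from the centres of the blocks meeting $S$. There are at most $Cn$ such annuli. By (I1), comparison of boundary conditions and FKG, the ratio is at least $e^{-Cn}$.

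Now raise the field from $0$ to $H$. The derivative of $\log(Z^-/Z^+)$ is $\sum_{x\in U\setminus S}(\langle\sigma_x\rangle^--\langle\sigma_x\rangle^+)$. Apply (1) with $r$ the distance from $x$ to the nearest line on which a coordinate lies in $\frac12\mathbb Z$, or with $r=a$ if that is larger. The sum is at most $Cna^{-15/8}$ in absolute value. Multiplying by $H$ gives $Cn$. ∎

Contracting $S$ to one vertex gives a ferromagnet. By Lemma 5, pinning $S$ to minus multiplies probabilities in this ferromagnet by at most $e^{Cn}$.

**Proposition 6.** *There is $A_0$ such that, for large $L$, all integers $t\in[A_0\sqrt L,L]$ and all row configurations $\xi,\zeta$,*
$$\left|\frac{P^t(\xi,\zeta)}{\mu(\zeta)}-1\right|\le e^{-ct}.$$

*Proof.* Let $\nu^-$ be the measure on the slab between times $0$ and $t$, with both boundary rows minus. Define the *depth* of a vertex as its distance to the boundary. Let $\mathcal C$ be the FK cluster of the boundary.

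*Step 1: $\mathcal C$ meets $O(L)$ blocks.* The blocks meeting $\mathcal C$ form at most two $*$-connected sets, which contain the boundary rows. All spins of $\mathcal C$ are minus, so all but $4L$ of these blocks have bad centres. By Lemmas 3 and 5, the probability that there are exactly $n$ of them is at most
$$e^{CL}\,ne^{4n}\,e^{-10(n-4L)}.$$
Hence $\mathcal C$ meets at most $C_1L$ blocks, except with probability $e^{-L}$.

*Step 2: restart at a thin section.* This step resembles the minimal section argument described in [BIV]. Put $d=\lfloor t/6\rfloor$. For $k=1,\dots,d$, let $\mathcal C_k$ be the cluster of the boundary within depth at most $k$. Let $S_k$ be its set of vertices at depth exactly $k$.

Stop at the first $k$ for which $S_k$ meets at most $C_1L/d$ blocks. On the event of Step 1, such a $k$ exists. To decide to stop at $k$, we need only reveal the edges of depth at most $k$ that touch $\mathcal C_k$.

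Given these edges, the remaining spins form an Ising model on a subgraph, pinned to minus on $S_k$ only. The lattice at depth greater than $k$ is intact. Apply Lemmas 3 and 5 again. The conditional probability that a minus path joins the middle row, at time $\lfloor t/2\rfloor$, to depth $d+3$ is at most
$$e^{CL/d}\cdot CLe^{-d}.$$
For $A_0$ large this is at most $e^{-ct}$.

*Step 3: the ratio bound.* Let $\pi^{\xi\zeta}$ be the law of the middle row given boundary rows $\xi,\zeta$. By (3), all these laws are within $\eta=Ce^{-ct}$ of $\pi^{--}$.

Put $F(\xi,\zeta)=P^t(\xi,\zeta)/\mu(\zeta)$. The Markov property gives, for every middle configuration $\omega$,
$$\frac{F(\xi,\zeta)F(\xi',\zeta')}{F(\xi,\zeta')F(\xi',\zeta)}=\frac{\pi^{\xi\zeta'}(\omega)\,\pi^{\xi'\zeta}(\omega)}{\pi^{\xi\zeta}(\omega)\,\pi^{\xi'\zeta'}(\omega)} .$$
Averaging under $\pi^{--}$ shows that, for some $\omega$, all four ratios $\pi^{\cdot\cdot}(\omega)/\pi^{--}(\omega)$ are within $8\eta$ of 1. Therefore
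$$F(\xi,\zeta)F(\xi',\zeta')=(1+O(\eta))\,F(\xi,\zeta')F(\xi',\zeta).$$
Integrating $\xi'$ and $\zeta'$ against $\mu$ gives $F=1+O(\eta)$. ∎

Taking the trace, we obtain
$$Z_L(t):=\sum_{j\ge0}x_j(L)^t\le1+e^{-ct}\qquad\text{for all integers }t\ge A_0\sqrt L .\tag{5}$$
For $t>L$ this follows from the case $t=L$, which gives $x_1\le e^{-c}$.

## 4. The sharp gap on a circle

**Proposition 7.** *For large $L$, we have $\limsup_{a\to0}x_1(L)\le\exp(-m+CL^{-1/4})$.*

*Proof.* We may restrict to values of $a$ for which $x_1\ge e^{-m}$.

*An increasing eigenfunction* (compare [Sim]). The operator $P$ preserves increasing functions, and these span all functions. So some increasing $f$ has a nonzero projection $\psi$ on the $x_1$-eigenspace. The function $\psi=\lim_{n}x_1^{-n}P^n(f-\mu f)$ is increasing and has mean zero. Normalize it by $\max\psi=\psi(+)=1$.

Then $\mu|\psi|\le2$. Proposition 6 with $s=\lceil A_0\sqrt L\rceil$ gives $x_1^s|\psi|=|P^s\psi|\le4$. Hence
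$$\|\psi\|_\infty\le e^{C\sqrt L}.\tag{6}$$

*A strong field detects $\psi$.* Let $X$ be $\Phi^a$ evaluated on the indicator of the slab of times $[-1,0)$. Tilt the cylinder measure by $e^{L^2X}$. Let $v\,d\mu$ be the resulting law of row $0$.

For small $a$, Lemma 3 applies inside the slab with $b=1/L$, because $L^2b^{15/8}\ge\kappa$. So a minus path crosses the slab with probability at most $\eta=CL^2e^{-L/4}$.

By (3), pinning row $-1$ to plus changes the tilted law of row $0$ by at most $\eta$. By FKG, removing the tilt afterwards lowers the mean of $\psi$. Thus
$$\langle v,\psi\rangle_\mu\ge P\psi(+)-2\eta\|\psi\|_\infty\ge\tfrac12e^{-m}.$$
Since $P\ge0$, this and (6) give, for every integer $t\geq 1$,
$$\langle v,P^tv\rangle_\mu-1\ge x_1^t\,e^{-C\sqrt L}.\tag{7}$$

*GHS removes the strong field.* Let $Y$ be the analogue of $X$ for the times $(t,t+1]$. Write $\operatorname{Cov}_{s,s'}$ for covariance after tilting by $e^{sX+s'Y}$. The Markov property and GHS give
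$$\log\langle v,P^tv\rangle_\mu=\log\frac{\langle e^{L^2(X+Y)}\rangle}{\langle e^{L^2X}\rangle\langle e^{L^2Y}\rangle}=\int_0^{L^2}\!\!\int_0^{L^2}\operatorname{Cov}_{s,s'}(X,Y)\,ds\,ds'\le L^4\operatorname{Cov}_{0,0}(X,Y).$$

Take $t=\lfloor L^{3/4}\rfloor$. We have $G(x)\le Ce^{-m|x|}$ for $|x|\ge1$. So Lemma 4 gives
$$\limsup_{a\to0}\operatorname{Cov}_{0,0}(X,Y)\le CL^2(e^{-mt}+e^{-cL})\le CL^2e^{-mt}.$$
Together with (7), this yields $\limsup_a x_1^t\le e^{C\sqrt L-mt}$. ∎

## 5. Counting states

Let $N_L(\theta)=\#\{j\ge1:x_j(L)\ge\theta\}$ and $\delta=\delta_L=L^{-1/8}$.

**Lemma 8** (compare [OAI]). *Fix $\theta_0>0$. For large $L$, uniformly in $a$ and in $\theta\ge\theta_0$,*
$$N_{2L}(\theta+2\delta)\le2N_L(\theta)+\#\{(i,j):i,j\ge1,\ x_i(L)x_j(L)\ge\theta\}.$$

*Proof.* Let $\lambda_L$ be the top eigenvalue of the unit-time transfer matrix. Computing the partition function of a torus in both directions gives $\lambda_L^tZ_L(t)=\lambda_t^LZ_t(L)$. Hence
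$$\frac{Z_{2L}(t)}{Z_L(t)^2}=\Big(\frac{\lambda_L^2}{\lambda_{2L}}\Big)^t\,\frac{Z_t(2L)}{Z_t(L)^2}.$$
Taking $t=L$ and using (5) shows that $(\lambda_L^2/\lambda_{2L})^L=1+O(e^{-cL})$. Put $t_0=\lceil A_0\sqrt{2L}\rceil$. Using (5) again, we find $c_1\in(0,1)$ such that
$$|Z_{2L}(t)-Z_L(t)^2|\le Ce^{-c_1L}\qquad(t_0\le t\le L).\tag{8}$$

We may assume $\theta+2\delta\le1$. Let $n=\lfloor c_1L/4\rfloor$ and
$$q(x)=\sum_{k\ge(\theta+\delta)n}\binom nkx^k(1-x)^{n-k}.$$
The monomials of $q$ have degrees in $[t_0,L]$. The absolute values of its coefficients sum to at most $3^n$. So (8) gives
$$\sum_{j\ge0}q(x_j(2L))=\sum_{i,j\ge0}q(x_i(L)x_j(L))+o(1).\tag{9}$$

Put $x_*=4^{-2/\theta_0}$. For $x\le x_*$ we have $q(x)\le2^nx^{\theta_0n}\le2^{-n}x^{t_0}$. By Hoeffding's inequality, $q\le e^{-2n\delta^2}$ on $[0,\theta]$ and $q\ge1-e^{-2n\delta^2}$ on $[\theta+2\delta,1]$. Since $n\delta^2/t_0\to\infty$, it follows that, uniformly on $[0,1]$,
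$$\mathbf 1_{x\ge\theta+2\delta}-o(1)x^{t_0}\le q(x)\le\mathbf 1_{x\ge\theta}+o(1)x^{t_0}.$$
Insert this in (9). By (5) the errors sum to $o(1)$. The counts are integers, so the lemma follows. ∎

**Proposition 9.** *For each $\theta>e^{-2m}$ there are $L_1,a_1,C$ such that $N_L(\theta)\le CL$ for all $L=2^kL_1$ and $a\le a_1$. If $\theta>e^{-m}$, they can be chosen so that $N_L(\theta)=0$.*

*Proof.* Take $\theta_0=e^{-2m}$ and a small $\varepsilon\in(0,1/4)$. By Proposition 7, we can choose $L_1$ and $a_1$ with
$$\sum_k2\delta_{2^kL_1}\le\varepsilon,\qquad x_1(L_1)\le e^{-m}+\varepsilon\quad(a\le a_1).$$
Lemma 8 implies $x_1(2L)\le\max(x_1(L),\theta_0)+2\delta_L$. Hence $x_1(2^kL_1)\le e^{-m}+2\varepsilon$ for all $k$. This proves the second claim.

It also gives $x_1^2<\theta':=e^{-2m}+5\varepsilon$. So the last term in Lemma 8 vanishes at every threshold at least $\theta'$. Iterating, and then using (5),
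$$N_{2^kL_1}(\theta'+\varepsilon)\le2^kN_{L_1}(\theta')\le2^k(\theta')^{-L_1}.\qquad∎$$

## 6. Proof of Theorem 1

Fix $\theta>e^{-2m}$. Let $L\to\infty$ along the sequence of Proposition 9, with any meshes $a=a_L\to0$.

Choose observables $F_j=e^{i\Phi(f_j)}$, $j\geq1$, with $f_j\in C_c^\infty(\{t>0\})$, whose vectors span a dense subspace of $\mathcal H$. Their components in $\Omega^\perp$ are functions $p\mapsto F_j(p)\in\mathcal K$. For almost every $p$, the vectors $F_j(p)$ span a dense subspace of $\mathcal K$. Put $X_p=\exp(-\sqrt{p^2+\mathsf M^2})$.

Let $c_{ij}(t,y)$ be the covariance of the time reflection of $\overline{F_i}$ with the translate of $F_j$ by $(t,y)$. For integers $t\ge0$ and almost every $p$, Fourier inversion gives
$$\int e^{-ipy}c_{ij}(t,y)\,dy=2\pi\langle F_i(p),X_p^tF_j(p)\rangle .$$

Define $c^L_{ij}$ in the same way on the lattice cylinder. Let $F_j^L$ be the centred conditional expectation of $F_j$ given row $0$. Let $q\in(2\pi/L)\mathbb Z$ be nearest to $p$, and let $\Pi_q$ project on momentum $q$. Then
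$$a\sum_ye^{-iqy}c^L_{ij}(t,y)=L\langle F_i^L,P^t\Pi_qF_j^L\rangle_\mu .$$

By Lemma 4 and Section 2.3, $c^L_{ij}$ converges to $c_{ij}$ and is bounded by $Ce^{-c|y|}$. So the left sides of the last two displays agree in the limit. Polynomial approximation then gives, for $\chi(x)=(x-\theta)_+$,
$$L\langle F_i^L,\chi(P)\Pi_qF_j^L\rangle_\mu\longrightarrow2\pi\langle F_i(p),\chi(X_p)F_j(p)\rangle .$$

Let $r_L(p)$ be the number of eigenvalues $x_j>\theta$, $j\ge1$, with momentum $q$. Every finite matrix formed from the left side has rank at most $r_L(p)$. Rank is lower semicontinuous, so
$$\operatorname{rank}\chi(X_p)\le\liminf_L r_L(p)\quad\text{for almost every }p.$$
Also $\int_{-\pi/a}^{\pi/a}r_L(p)\,dp\le2\pi N_L(\theta)/L$. Fatou's lemma and Proposition 9 give
$$\int_{\mathbb R}\operatorname{rank}\chi(X_p)\,dp\le2\pi\liminf_L\frac{N_L(\theta)}L<\infty .$$

If $E<-\log\theta$, the integrand is at least $\operatorname{rank}\mathbf 1_{[0,E]}(\mathsf M)$ on an interval around $p=0$. So this rank is finite for every $E<2m$. By the second part of Proposition 9, it is zero for $E<m$. Since $m\in\operatorname{supp}\rho\subset\operatorname{spec}\mathsf M$, this proves (a).

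It follows that $\operatorname{supp}\rho\cap[0,E]$ is finite for every $E<2m$. An isolated point of the support of a measure is an atom. This proves (b).

For (c), let $\tau=0$. On the cylinder, $\langle\sigma_0;\sigma_{(t,0)}\rangle\le x_1(L)^t$. Let $L\to\infty$ at fixed small $a$ and apply Proposition 9. This gives $\liminf_a\mathfrak m(H)/a\ge m$.

Conversely, the spectral representation of the plane lattice covariance and (4) give, for $t\geq1$,
$$\langle\sigma_0;\sigma_{(t,y)}\rangle\le\langle\sigma_0;\sigma_{(t,0)}\rangle\le Ca^{1/4}e^{-(t-1)\mathfrak m(H)/a}.$$
Passing to the limit gives $m\ge\limsup_a\mathfrak m(H)/a$.

This proves convergence along $H=hk^{-15/8}$, $k\in\mathbb N$. By GHS, $\mathfrak m$ is monotone, so the full limit exists. It equals $m(0,h)h^{-8/15}=m(0,1)$ by scaling. ∎

## 7. Proof of Theorem 2

Choose the unit of length so that $m_0=1$. In this section constants do not depend on $h\le1$. We write $G_h$ and $\rho_h$ to show the dependence on $h$.

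In the zero-field plus state, every minus path is surrounded by a dual-open circuit. By (I1), a minus path from a given block therefore reaches distance $r$ with probability at most $Ce^{-cr}$. By FKG this bound survives adding positive fields or pinning spins to plus. So the planar statements of Lemma 4 hold for such measures, uniformly for fields in $[0,H]$.

### 7.1 The exact solution at zero field

We use two further classical results [SML, WMTB, PT, Pal].

**(I4)** The measure $\rho_0$ is supported on $[2,\infty)$. On $(2,4)$ it has a positive density, which is $O(\sqrt{s-2})$ near $2$.

**(I5)** Let $T_0$ be the symmetric one-step transfer matrix of the strip $|y|<W$, with plus sides and zero field. Let $\Omega_0$ be its positive unit eigenvector. Write $S(g)=a^{7/8}\sum_yg(y)\sigma_y$ for the field on a row.

Let $U,V$ be $\mathbb C^2$-valued functions on the midpoints of the edges of a row, with $\|U\|^2=a\sum|U|^2$. Let $Q(U,V)$ be the product of the two Jordan–Wigner fermions smeared with $U$ and $V$. It is bilinear, and $\|Q(U,V)\|\le\|U\|\|V\|$. For $U,V$ supported away from the sides,
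$$\sigma_yQ(U,V)\sigma_y=Q(s_yU,s_yV),\qquad T_0Q(U,V)T_0^{-1}=Q(t_aU,t_aV).$$
Here $s_y=\operatorname{sgn}(\cdot-y)$, and $t_a$ is a finite-range convolution with bounded coefficients. In a suitable basis of $\mathbb C^2$, smooth $U$ satisfy
$$t_aU=U-a\mathcal DU+O(a^2),\qquad \mathcal D=\begin{pmatrix}1&p\\p&-1\end{pmatrix},\qquad p=-i\partial_y .$$

Write $p=\sinh\vartheta$. Let $e(p)$ be the unit eigenvector of $\mathcal D$ with eigenvalue $\cosh\vartheta$ and positive first entry. Suppose that $\hat U=\hat ue$ and $\hat V=\hat ve$. Let $W\to\infty$ and then $a\to0$. In this limit the vectors $Q(U,V)\Omega_0$ are orthogonal to $\Omega_0$ and have the inner products of the two-kink states $(u\otimes v-v\otimes u)/\sqrt2$. Moreover, for a constant $c_0\ne0$,
$$\langle S(g)\Omega_0,Q(U,V)\Omega_0\rangle\to c_0\iint\hat g(-p-p')\,\hat u(p)\hat v(p')\,\frac{\tanh\frac{\vartheta-\vartheta'}2}{\sqrt{\cosh\vartheta\cosh\vartheta'}}\,dp\,dp'.\tag{10}$$

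### 7.2 Proof of (a)

By GHS and (4), the field raises $a^{-1/8}\langle\sigma_0\rangle$ by at most $Ch$. The Griffiths and GHS inequalities therefore give $G_0-Ch\le G_h\le G_0$. Hence, for $t>0$, the quantity
$$\int G_h(t,y)\,dy=\pi\int e^{-st}s^{-1}\rho_h(ds)$$
is bounded by its value at $h=0$ and converges to that value.

So $m\ge2$, and $\rho_h\to\rho_0$ vaguely. Since $2m\ge4$, part (a) follows from Theorem 1 and (I4). Taking $t=1/u$ also gives
$$\rho_h([2,2+u])\le Cu^{3/2}\qquad(0<u\le1).\tag{11}$$

### 7.3 Proof of (b)

Put $z=z_n$, $w=(2\bar\sigma h)^{-1/3}$ and $\ell=w^{5/2}$. By Theorem 1, it suffices to show that $\operatorname{supp}\rho_h$ comes within $o(w^{-2})$ of $2+zw^{-2}$.

In the strip, apply the field only on $|y|\le\ell$. The transfer matrix is
$$T=ET_0E,\qquad E=e^{HM/2},\qquad M=\sum_{|y|\le\ell}\sigma_y .$$
Multiply $T_0$ by a constant so that $\|T\|=1$. Let $\Omega_h$ be the positive unit eigenvector of $T$. Limits are always taken in the order $W\to\infty$, then $a\to0$, then $h\to0$.

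**The trial state.** Let
$$\mathsf K=-\tfrac12(\partial_1^2+\partial_2^2)+|y_1-y_2| .$$
Fix a small $\varepsilon>0$. We choose a real $g\in C_c^\infty(\mathbb R)$ and an antisymmetric finite sum $\varphi=\sum_ju_j\otimes v_j$, with $u_j,v_j\in C_c^\infty(\mathbb R)$, such that $\|g\|=\|\varphi\|=1$ and
$$\|(\mathsf K-z)\varphi\|\le\varepsilon,\qquad\int_{|p|>\varepsilon}|\hat g|^2\le\varepsilon,\qquad\Big|\int g(y)\,(\partial_1-\partial_2)\varphi(y,y)\,dy\Big|\ge c_z .\tag{12}$$
Here $c_z>0$ does not depend on $\varepsilon$. To find them, take $g$ widely spread and approximate the normalized function
$$g\big(\tfrac{y_1+y_2}2\big)\operatorname{sgn}(y_1-y_2)\operatorname{Ai}(|y_1-y_2|-z)$$
in a weighted $C^2$ norm. This works because $\operatorname{Ai}(-z)=0$ and $\operatorname{Ai}'(-z)\ne0$. Constants in the error terms below may depend on $g$ and $\varphi$.

Write $u^w(y)=w^{-1/2}u(y/w)$ and $Ju=(u,pu/2)$. Define
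$$A=\sum_jQ(Ju_j^w,Jv_j^w),\qquad\Psi=A\Omega_h,\qquad \xi=\big(S(g^w)-\langle S(g^w)\rangle_h\big)\Omega_h .$$

**Step 1: the vacuum changes little.** The law of a row is $\Omega_h^2$. Let $P_1$ be the one-step Markov operator of the rows, and let $\tilde S$ be the centred version of $S(\mathbf 1_{[-\ell,\ell]})$. Differentiating the Gibbs weight gives $\partial_h\log\Omega_h^2=a\sum_{k\in\mathbb Z}P_1^{|k|}\tilde S$. By GHS and (4),
$$4\|\partial_h\Omega_h\|^2=a^2\sum_{k,k'}\langle\tilde S,P_1^{|k|+|k'|}\tilde S\rangle\le C\ell .$$
Integrating in the field at fixed $\ell$ gives
$$\|\Omega_h-\Omega_0\|\le Ch\sqrt\ell\le Cw^{-7/4}.\tag{13}$$

**Step 2: $\Psi$ is an approximate eigenvector.** Direct computation gives
$$\mathcal DJu^w=J(1+p^2/2)u^w+O(w^{-3}).$$
Let $A'$ be defined like $A$, with $\varphi$ replaced by $-\frac12(\partial_1^2+\partial_2^2)\varphi$. Then
$$\tilde A:=T_0AT_0^{-1}=A-a\big(2A+w^{-2}A'+O(w^{-3})\big)+O(a^2).\tag{14}$$

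For fixed $h$ we have $\|E-1\|=O(a^{7/8})$. So $EA=AE+\frac H2[M,A]+O(a^{7/4})$. Commuting $A$ through the three factors of $T$ gives
$$TA\Omega_h=\tilde A\Omega_h+\tfrac12(1+T)\,H[M,A]\,\Omega_h+O(a^{7/4}).\tag{15}$$

Put $A_y=\frac12(A-\sigma_yA\sigma_y)$, so that $[M,A]=-2\sum_yA_y\sigma_y$. By (I5), $A_y=0$ for $|y|>Cw$, and
$$\|A_y-A_{y'}\|\le C(|y-y'|/w)^{1/2}.$$
Put $\Delta_y=a^{7/8}\sigma_y-a\bar\sigma$. Let $I\subset[-Cw,Cw]$ be an interval of length $r\ge a$. The bound (4) and the $O(h)$ shift of the magnetization give
$$\Big\|\sum_{y\in I}\Delta_y\Omega_h\Big\|\le C\min(r^{7/8},r^{1/2}).$$

Write $y\mapsto A_y$ as a telescoping sum of step functions on dyadic intervals. At scale $r$ there are $O(w/r)$ intervals, and each step has norm $O(\sqrt{r/w})$. Therefore
$$\Big\|\sum_yA_y\Delta_y\Omega_h\Big\|\le C\sum_{\substack{r\text{ dyadic}\\ r\le Cw}}\sqrt{w/r}\,\min(r^{7/8},r^{1/2})\le C\sqrt w\log w .$$
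With $B=a\sum_yA_y$, and since $2\bar\sigma h=w^{-3}$, this says
$$H[M,A]\Omega_h=-a\big(w^{-3}B\Omega_h+O(w^{-5/2}\log w)\big).\tag{16}$$

As $a\to0$ we have $\|t_aU-U\|\to0$ for the piecewise smooth functions $U$ appearing in $B$. So $\|T_0BT_0^{-1}-B\|\to0$, and hence $(T-1)B\Omega_h\to0$. Combining (14)–(16),
$$\Big(\frac{1-T}a-2-zw^{-2}\Big)\Psi=w^{-2}\big(A'+w^{-1}B-zA\big)\Omega_h+o(w^{-2}).$$

The operator in brackets on the right is bounded uniformly in $w$. By (13), we may replace $\Omega_h$ by $\Omega_0$ there. For each $u\in L^2$, the function $(u^w,0)$ is within $o(1)$ of the positive spectral subspace of $\mathcal D$. Also,
$$\int\tfrac12\big(\varphi-(s_y\otimes s_y)\varphi\big)\,dy=|y_1-y_2|\,\varphi .$$
So (I5) gives
$$\|\Psi\|\to\sqrt2,\qquad\|(A'+w^{-1}B-zA)\Omega_0\|\to\sqrt2\,\|(\mathsf K-z)\varphi\| .$$

Put $X=T^{1/a}$, $x_*=\exp(-2-zw^{-2})$ and $\eta=\varepsilon w^{-2}$. The map $x\mapsto x^{1/a}$ is $a^{-1}$-Lipschitz on $[0,1]$. We conclude that
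$$\|(X-x_*)\Psi\|\le(\sqrt2+o(1))\,\eta .\tag{17}$$

**Step 3: the spin field overlaps with $\Psi$.** The function $Ju^w$ is within $O(w^{-3})$ of the positive spectral subspace of $\mathcal D$. The kernel in (10) equals $(p-p')/2$ to first order at zero. Put $S_0=S(g^w)-\langle S(g^w)\rangle_0$. Rescaling (10) and using (12),
$$|\langle S_0\Omega_0,A\Omega_0\rangle|\ge(c\,c_z-o(1))\,w^{-3/2}.$$

The variable $S(g^w)$ is $w^{-1/2}$ times a sum of $O(w)$ block variables. These have bounded moments by (2), and they are exponentially mixing by Lemma 4. So every centred moment of $S(g^w)$ is bounded, in both vacua. The two means differ by $O(h\sqrt w)=O(w^{-5/2})$. By Hölder's inequality and (13),
$$\|S_0(\Omega_h-\Omega_0)\|\le\|\Omega_h-\Omega_0\|^{7/8}\,\|S_0^8(\Omega_h-\Omega_0)\|^{1/8}=O(w^{-49/32}).$$
All these errors are $o(w^{-3/2})$. Hence $|\langle\xi,\Psi\rangle|\ge(c\,c_z-o(1))w^{-3/2}$.

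Let $R(x)=\big(1+(x-x_*)^2/\eta^2\big)^{-1}$. By (17), $\langle\Psi,R(X)^{-1}\Psi\rangle\le5$ for small $h$. The Cauchy–Schwarz inequality gives
$$\langle\xi,R(X)\xi\rangle\ge\tfrac15|\langle\xi,\Psi\rangle|^2\ge c_z'\,w^{-3},\tag{18}$$
where $c_z'>0$ does not depend on $\varepsilon$.

**Step 4: return to the plane.** The moments $\langle\xi,X^t\xi\rangle$ are covariances of row fields at time separation $t$. By Lemma 4 and (2), they differ by $O(e^{-c\ell})$ from their values in the plane with field $H$ everywhere.

The function $R$ is analytic and bounded on $|\operatorname{Im}x|\le\eta/2$. By Bernstein's approximation theorem, some polynomial of degree $k$ approximates it on $[0,1]$ within $C\eta^{-1}e^{-c\eta k}$. Take $k=\lfloor c'\ell\rfloor$ with $c'$ small. Since $\eta k\asymp\sqrt w$, the error is $o(w^{-3})$. The polynomial is then bounded on $[0,1]$, so the absolute values of its coefficients sum to at most $C6^k$. This factor is absorbed by $e^{-c\ell}$.

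So (18) holds in the plane, up to $o(w^{-3})$. Now let $a\to0$. The plane covariances of row fields are monotone in $t$, so Section 2.3 gives their convergence for each $t>0$. Spectral mass escaping to $x=0$ contributes only $O(\eta^2)$. We obtain
$$\iint R\big(e^{-\sqrt{s^2+p^2}}\big)\,\frac{|\widehat{g^w}(p)|^2}{\sqrt{s^2+p^2}}\,dp\,\rho_h(ds)\ge(c_z''-o(1))\,w^{-3},\tag{19}$$
where $c_z''>0$ does not depend on $\varepsilon$.

Suppose that, for some $d>0$ and a sequence $h\to0$, the support of $\rho_h$ stays at distance at least $dw^{-2}$ from $2+zw^{-2}$. Split (19) according to the energy $\sqrt{s^2+p^2}$.

Consider first the energies at distance at least $dw^{-2}/2$ from $2+zw^{-2}$. Group them by their dyadic distance $u$ from that point. By (11), they contribute at most
$$C\sum_{u\ge dw^{-2}/2}(\eta/u)^2(u+zw^{-2})^{3/2}+O(\eta^2)\le C_{d,z}\,\varepsilon^2w^{-3}+O(w^{-4}).$$

The remaining energies come from masses $s\le2+(z-d)w^{-2}$ and momenta $|p|\ge c\sqrt d/w$. By (11) and (12), they contribute at most $C_z\varepsilon w^{-3}$ once $\varepsilon<c\sqrt d$.

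For small $\varepsilon$ these bounds contradict (19). This proves (b). ∎

## References

- **[BIV]** T. Bodineau, D. Ioffe, Y. Velenik, Rigorous probabilistic analysis of equilibrium crystal shapes, *J. Math. Phys.* 41 (2000).
- **[BM]** J. van den Berg, C. Maes, Disagreement percolation in the study of Markov fields, *Ann. Probab.* 22 (1994).
- **[C]** F. Camia, Towards conformal invariance and a geometric representation of the 2D Ising magnetization field, arXiv (2012).
- **[CGN]** F. Camia, C. Garban, C. M. Newman, Planar Ising magnetization field I, *Ann. Probab.* 43 (2015); II, *Ann. Inst. H. Poincaré Probab. Stat.* 52 (2016).
- **[CHI]** D. Chelkak, C. Hongler, K. Izyurov, Conformal invariance of spin correlations in the planar Ising model, *Ann. of Math.* 181 (2015).
- **[CJN1]** F. Camia, J. Jiang, C. M. Newman, Exponential decay for the near-critical scaling limit of the planar Ising model, *Comm. Pure Appl. Math.* 73 (2020); arXiv:1707.02668.
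- **[CJN2]** F. Camia, J. Jiang, C. M. Newman, A Gaussian process related to the mass spectrum of the near-critical Ising model, arXiv:1910.12742.
- **[DAM]** L. D'Alimonte, I. Manolescu, Near-critical Ornstein–Zernike theory for the planar random-cluster model, arXiv:2510.13648.
- **[DHN]** H. Duminil-Copin, C. Hongler, P. Nolin, Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model, *Comm. Pure Appl. Math.* 64 (2011).
- **[DM]** H. Duminil-Copin, I. Manolescu, Planar random-cluster model: scaling relations, *Forum Math. Pi* 10 (2022); arXiv:2011.15090.
- **[FZ]** P. Fonseca, A. Zamolodchikov, Ising field theory in a magnetic field: analytic properties of the free energy, arXiv:hep-th/0112167.
- **[GJ]** J. Glimm, A. Jaffe, *Quantum Physics*, 2nd ed., Springer, 1987.
- **[KR]** F. R. Klausen, A. Raoufi, Mass scaling of the near-critical 2D Ising model using random currents, *J. Stat. Phys.* 188 (2022).
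- **[MW]** B. M. McCoy, T. T. Wu, Two-dimensional Ising field theory in a magnetic field: breakup of the cut in the two-point function, *Phys. Rev. D* 18 (1978), 1259.
- **[OAI]** OpenAI, An isolated particle pole for the two-dimensional O(3) spin field, preprint, October 2026, github.com/openai/math.
- **[Ott]** S. Ott, Sharp asymptotics for the truncated two-point function of the Ising model with a positive field, arXiv:1810.06869.
- **[Pal]** J. Palmer, *Planar Ising Correlations*, Birkhäuser, 2007.
- **[Park]** S. C. Park, Massive scaling limit of the Ising model: subcritical analysis and isomonodromy, arXiv:1811.06636.
- **[PT]** J. Palmer, C. Tracy, Two-dimensional Ising correlations: convergence of the scaling limit, *Adv. Appl. Math.* 2 (1981); Two-dimensional Ising correlations: the SMJ analysis, *ibid.* 4 (1983).
- **[Sim]** B. Simon, Correlation inequalities and the mass gap in $P(\phi)_2$. I, *Comm. Math. Phys.* 31 (1973).
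- **[SML]** T. D. Schultz, D. C. Mattis, E. H. Lieb, Two-dimensional Ising model as a soluble problem of many fermions, *Rev. Mod. Phys.* 36 (1964).
- **[WMTB]** T. T. Wu, B. M. McCoy, C. A. Tracy, E. Barouch, Spin-spin correlation functions for the two-dimensional Ising model: exact theory in the scaling region, *Phys. Rev. B* 13 (1976), 316.
- **[Z]** A. B. Zamolodchikov, Integrals of motion and S-matrix of the (scaled) $T=T_c$ Ising model with magnetic field, *Int. J. Mod. Phys. A* 4 (1989).
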